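\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\lambda}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[Stable blowup without a limiting profile]{Stable blowup without a limiting profile for wave maps into compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
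We consider wave maps from the $(1+3)$-dimensional Minkowski space into a compact simple Lie group of rank at least two, such as the $SU(3)$ chiral model. The self-similar solution of Shatah and Turok--Spergel embeds in every such group. We prove that its blowup is stable, globally in space and without symmetry assumptions. In contrast to the case of the sphere, however, the rescaled solution generically has no limit. For an open and dense set of perturbations, the profile moves along a one-parameter subgroup and covers the distance $\kappa|\log(T-t)|^{1/2}$, where $\kappa$ depends neither on the data nor on the group. The proof includes a short derivation of mode stability for all angular momenta.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $G$ be a compact connected simple Lie group with Lie algebra $\mf g$. We realize it as a group of unitary matrices and equip it with a bi-invariant metric. Wave maps $U:\R^{1+3}\to G$, also known as principal chiral fields, are the solutions of
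\begin{equation}\label{Eq:WM}
\partial^\mu(U^{-1}\partial_\mu U)=0,\qquad U(0,\cdot)=U_0,\qquad \partial_tU(0,\cdot)=U_1,
\end{equation}
where the signature is $(-,+,+,+)$. The equation is invariant under the Poincar\'e group, under dilations, and under $U\mapsto LUR$ for $L,R\in G$. It is energy-supercritical.

For $G=SU(2)=\mathbb S^3$, Shatah \cite{Sha} constructed a self-similar blowup solution, and Turok and Spergel \cite{TS} found one in closed form. Identify $\mf{su}(2)$ with the imaginary quaternions $\R^3$, and write $\xi=\rho\omega$ with $|\omega|=1$. The explicit solution is
\begin{equation}\label{Def:Phi}
\Phi\Big(\frac{x}{T-t}\Big),\qquad \Phi(\xi)=e^{f(\rho)\omega}=\frac{(1+\xi)^2}{1+\rho^2},\qquad f(\rho)=2\arctan\rho .
\end{equation}
Numerical experiments suggest that generic blowup for $\mathbb S^3$ consists of convergence to this profile \cite{BCT,BB}. For data near \eqref{Def:Phi} this is now a theorem \cite{Glo,DM}.

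Every $G$ contains a distinguished copy of $SU(2)$, whose Lie algebra $\mf s$ belongs to the highest root. For $SU(N)$ it is the upper left $2\times2$ block. So \eqref{Def:Phi} solves \eqref{Eq:WM} for every $G$, and one may ask whether it still attracts nearby solutions. We normalize the metric so that this $SU(2)$ is the unit sphere, and split
\begin{equation}\label{Eq:split}
\mf g=\mf s\oplus\mf c\oplus\mf m
\end{equation}
orthogonally, where $\mf c$ is the centralizer of $\mf s$. The space $\mf m$ is nontrivial exactly when $G$ has rank at least two.

\subsection{The main result}
Put $\Lambda=\xi\cdot\nabla$. The solution \eqref{Def:Phi} with $T=1$ has data $(\Phi,\Lambda\Phi)$. We denote by $\Phi_v$ the profile of its image under the Lorentz boost with velocity $v$ that fixes the singular point.

\begin{theorem}\label{Thm:Main}
There are universal constants $k\in\mathbb N$ and $\kappa>0$ with the following property. For every $G$ of rank at least two there is $\varepsilon>0$ such that, on the set $\mc U$ of smooth data with
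\[
\|(U_0,U_1)-(\Phi,\Lambda\Phi)\|_{H^{k+1}\times H^{k}(\R^3)}<\varepsilon,
\]
the statements below hold.
\begin{enumerate}
\item[(i)] \emph{Stable blowup.} For each datum there are $T>0$ and $X\in\R^3$ such that \eqref{Eq:WM} has a unique smooth solution on $([0,T]\times\R^3)\setminus\{(T,X)\}$, and $|\nabla U(t,X)|\simeq(T-t)^{-1}$.
\item[(ii)] \emph{Asymptotics.} There are $v\in\R^3$, $L,R\in G$ and $b\in\mf m$, with $|b|=\kappa$ or $b=0$, such that
\begin{equation}\label{Eq:Asym}
U\big(t,X+(T-t)\xi\big)=L\,e^{\sqrt\tau\, b}\,\Phi_v(\xi)\,e^{\sqrt\tau\, b}R+\varphi(\tau,\xi),\qquad \tau=\log\frac{T}{T-t},
\end{equation}
and $\varphi(\tau,\cdot)\to0$ locally uniformly on $\R^3$ as $\tau\to\infty$. The norm of $\varphi$ in $H^k(|\xi|<3)$ is $O(\tau^{-1/2}\log\tau)$. It decays exponentially if $b=0$.
\item[(iii)] \emph{Generic winding.} The data for which $b\neq0$ form an open and dense subset of $\mc U$.
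\end{enumerate}
\end{theorem}

\begin{remark}
At $\xi=-v$ the main term in \eqref{Eq:Asym} equals $Le^{2\sqrt\tau b}R$. Hence for $b\neq0$ the rescaled solution does not converge. Its limit points form a continuum of different self-similar profiles. Data with values in $SU(2)$ have $b=0$.
\end{remark}

\begin{remark}
The constant is $\kappa=\sqrt{2\pi/D}$, where $D$ is defined in Lemma \ref{Lem:Sign} by two linear ODEs that do not involve $G$.
\end{remark}

\begin{remark}
The choice of $\mf s$ is forced. For an $\mf{su}(2)$ subalgebra not conjugate to $\mf s$, the complement contains a representation of spin $s\geq1$. Formula \eqref{Eq:Hyp} below then gives a growing mode $e^{(2s-1)\tau}(1+\rho^2)^{-s}$ that does not come from a symmetry.
\end{remark}

\begin{remark}
The analysis near the singularity uses only the data in a fixed ball, so it also yields open sets of finite energy data with this behavior. The theorem concerns a neighborhood of one large solution. It does not settle the conjecture of \cite{BCT,BB} about arbitrary large data.
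\end{remark}

\subsection{Related results and discussion}
For corotational maps into spheres, stability of the explicit profile in the backward lightcone goes back to Donninger \cite{Don} and Donninger, Sch\"orkhuber and Aichelburg \cite{DSA}. The underlying spectral problem was solved in \cite{CDX,CDG}. Glogi\'c \cite{Glo} proved stability on all of space in every dimension $d\geq3$, and that paper is our starting point. The symmetry assumption was removed recently. Weissenbacher, Koch and Donninger \cite{WKD} proved mode stability for $\mathbb S^3$, and Donninger and Moscatelli \cite{DM2,DM} proved mode stability for $d\geq 4$ and nonlinear stability in the lightcone for all $d\geq3$. In these works the neutral modes all come from symmetries, and the solution converges to one profile at a power rate in $T-t$. For larger groups, collapse has been simulated in the literature on cosmic textures \cite{BT,SCP}. We know of no rigorous stability result.

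Theorem \ref{Thm:Main} shows that convergence to a profile is not the generic behavior in these models. The linearized flow has a Jordan block at the eigenvalue zero, so the solution is linearly unstable modulo symmetries in the weakest possible way. Stability is decided by the sign of a cubic term.

The theorem also bears on uniqueness of blowup limits. For energy minimizing harmonic maps into analytic targets, a tangent map with an isolated singularity is unique by a theorem of Simon \cite{Sim}. The counterexample of White \cite{Whi} uses a specially built smooth target. So does the example of nonunique bubbling for two-dimensional wave maps by Engelstein and Mendelson \cite{EM}. Here the target is a symmetric space, and uniqueness fails on an open set of data.

Several ideas below are borrowed. The high-order energy estimate follows \cite{DM}, and the separation by angular momentum follows \cite{WKD}. Mode stability has been studied through ratios of Taylor coefficients in \cite{Biz,CDG}. Our expansion needs no quasi-solutions, and it reproves the result of \cite{WKD} along the way. The lightcone identity \eqref{Eq:Cone} is analogous to the horizon conservation laws of Aretakis \cite{Are}.

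\subsection{Outline of the proof of the main result}
In Section \ref{Sec:Sim} we pass to similarity variables. The linearized equation decouples according to \eqref{Eq:split}, and it has an explicit solution that grows linearly in $\tau$. In Sections \ref{Sec:Semi} and \ref{Sec:Spec} we show that this solution and the symmetries account for the whole nondecaying part of the linear flow.

The growing solution describes motion of the profile with a constant velocity $a\in\mf m$. In Section \ref{Sec:Approx} we extend it to an approximate nonlinear solution and find that the velocity must obey
\[
a'=-\tfrac D\pi|a|^2a,\qquad D>0.
\]
Thus $|a|\simeq\tau^{-1/2}$, which tends to zero but is not integrable. In Section \ref{Sec:Strong} we show by modulation and shooting that true solutions follow this law. In Section \ref{Sec:Proof} we treat the exterior region and prove genericity.

\subsection{Notation and conventions}
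We write $\B_r$ for the ball of radius $r$ about the origin in $\R^3$, and $\mean{\cdot}$ for the mean over $\omega\in\mathbb S^2$. Throughout,
\[
w=\frac1{1+\rho^2}=\cos^2\frac f2,\qquad g=e^{f\omega/2}=\frac{1+\xi}{\sqrt{1+\rho^2}},
\]
so that $\Phi=g^2$ and $\sin f=2\rho w$. Constants in $\lesssim$ may depend on $G$.

\section{Equation in similarity variables}\label{Sec:Sim}

\subsection{The Lie algebra}
Let $e_1,e_2,e_3$ be the unit quaternions in $\mf s$. Every root other than the highest root and its negative pairs with the highest coroot to $0$ or $\pm1$. So $\mf s$ acts on $\mf s,\mf c,\mf m$ with spin $s=1,0,\frac12$ respectively. On $\mf m$ the operators $J_p=\ad p$, $p\in\mf s$, are skew and multiply like imaginary quaternions. We abbreviate $J=J_\omega$ and $J_i=J_{e_i}$. The element $\iota=-1\in SU(2)$ acts by $\Ad\iota=-1$ on $\mf m$ and trivially on $\mf s\oplus\mf c$. In particular $[\mf m,\mf m]\subseteq\mf s\oplus\mf c$.

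The next identity is familiar from quaternion-K\"ahler geometry. It is the reason why $\kappa$ does not depend on $G$.

\begin{lemma}\label{Lem:Alg}
For $a\in\mf m$ we have $[a,Ja]=|a|^2\omega+\mu_\omega$, where $\mu_\omega\in\mf c$ is linear in $\omega$ and quadratic in $a$. Moreover, $\mean{J[\mu_\omega,a]}=-|a|^2a$.
\end{lemma}

\begin{proof}
By invariance of the metric, $([a,Ja]\,|\,p)=(Ja\,|\,J_pa)=|a|^2\omega\cdot p$ for $p\in\mf s$. This gives the first claim. Write $\mu_i=\mu_{e_i}$. Conjugating by $e_1\in SU(2)$, we get $[J_1a,J_2a]=-\Ad e_1[a,J_3a]=|a|^2e_3-\mu_3$. The Jacobi identity for $a,J_1a,J_2a$ therefore reads
\[
0=3|a|^2J_3a+J_2[\mu_1,a]-[\mu_3,a]-J_1[\mu_2,a]=J_3\Big(3|a|^2a+\sum_iJ_i[\mu_i,a]\Big).
\]
The mean in question is one third of the last sum.
\end{proof}

\subsection{Similarity variables}
Given $(T,X)$, we set
\[
\tau=\log\frac T{T-t},\qquad \xi=\frac{x-X}{T-t},\qquad \mc E(U)=(T-t)^2\partial^\mu(U^{-1}\partial_\mu U).
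\]
In these variables $\mc E$ is autonomous, and $(T-t)\partial_t=\partial_\tau+\Lambda$. When $\partial_\mu$ appears below, we suppress the corresponding power of $T-t$.

Near $\Phi$ we use the chart $U=ge^\psi g$, with $\psi\in\mf g$. The linearization of $\mc E$ at $\Phi$ is $\Ad g^{-1}\mc J$, where
\[
\mc J=\big(\partial^\mu-\ad(\partial^\mu g\,g^{-1})\big)\big(\partial_\mu+\ad(g^{-1}\partial_\mu g)\big).
\]
We have
\[
g^{-1}\partial_ig=w(e_i-\xi\times e_i),\qquad \partial_ig\,g^{-1}=w(e_i+\xi\times e_i),\qquad g^{-1}\partial_tg=\partial_tg\,g^{-1}=w\xi.
\]
Inserting these, with $\mc S_i=\frac12\ad e_i$ and $\Omega=\xi\times\nabla$, we obtain
\begin{equation}\label{Eq:J}
\begin{gathered}
\mc J=-(\partial_\tau+\Lambda+1)(\partial_\tau+\Lambda)+\Delta-\mc V,\\
\mc V=4w\,\mc S\cdot\Omega+4(1-\rho^2)w^2\,\mc S\cdot\mc S.
\end{gathered}
\end{equation}
For $\mb u=(\psi,(\partial_\tau+\Lambda)\psi)$, equation \eqref{Eq:WM} takes the form
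\begin{equation}\label{Eq:Evol}
\partial_\tau\mb u=\mb L\mb u+\mb N(\mb u),\qquad \mb L=\begin{pmatrix}-\Lambda&1\\ \Delta-\mc V&-\Lambda-1\end{pmatrix}.
\end{equation}
The first component of $\mb N(\mb u)$ is zero. The second is a smooth function of $(\xi,u_1,\nabla u_1,u_2)$ that vanishes to second order at $\mb u=0$.

\subsection{Rotating profiles}
Let $a\in\mf m$, let $\theta$ be a real function, and let $V$ be a map into $G$. Put $\tilde a=\Ad V^{-1}a$. Direct differentiation gives
\begin{multline}\label{Eq:Twist}
\Ad e^{\theta a}\,\mc E\big(e^{\theta a}Ve^{\theta a}\big)=\mc E(V)+(\partial^\mu\partial_\mu\theta)(a+\tilde a)\\
+\partial^\mu\theta\,[\tilde a-a,V^{-1}\partial_\mu V]-\partial^\mu\theta\,\partial_\mu\theta\,[a,\tilde a].
\end{multline}
For $V=\Phi$ we have $\tilde a=e^{-fJ}a$. If $\theta$ is radial, the terms linear in $a$ add up to
\[
2w^{-1/2}\,\partial^\mu(w\,\partial_\mu\theta)\,e^{-fJ/2}a.
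\]
They vanish for
\begin{equation}\label{Def:chi}
\theta=\tau+\chi(\rho),\qquad \chi(\rho)=\int_1^\rho h,\qquad h(\rho)=\frac{(1+\rho^2)\arctan\rho-\rho}{2\rho^2}.
\end{equation}
Indeed, with $A=\rho^2w(1+\rho h)$ and $B=\rho^2wh$, the equation $\partial^\mu(w\partial_\mu\theta)=0$ reads $\rho A'-A=B'$, and both sides equal $\rho^2w^2$. Note that $\chi$ is a smooth function of $\xi\in\R^3$. In the chart, this says that
\begin{equation}\label{Eq:Jordan}
\mc J\big(2\cos\tfrac f2\,(\tau+\chi)\,a\big)=0\qquad\text{for all }a\in\mf m.
\end{equation}

\section{Functional setup}\label{Sec:Semi}

\noindent Fix $r\in\{3,4\}$ and let $\mc H_k=H^k\times H^{k-1}(\B_r;\mf g)$, with norm $\|\cdot\|_k$. We complexify this space for spectral arguments. For $k\geq3$ the space $H^{k-1}$ is an algebra, so $\mb N$ is a smooth map near $0\in\mc H_k$, with $\mb N(0)=0$ and $D\mb N(0)=0$.

\begin{proposition}\label{Prop:Semi}
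The operator $\mb L$ generates a strongly continuous semigroup $\mb S(\tau)$ on every $\mc H_k$, $k\geq1$. There is a universal $k_0$ such that for $k\geq k_0$ the essential spectral radius of $\mb S(1)$ is at most $e^{-1}$. The spectrum of $\mb L$ in $\Re\la\geq-\frac12$ then consists of finitely many eigenvalues of finite algebraic multiplicity, with smooth generalized eigenfunctions.
\end{proposition}

\begin{proof}
The cone $|x-X|\leq r(T-t)$ is a domain of determinacy. For $\mc V=0$ we therefore get the semigroup by extending the data, solving the wave equation and restricting. Since $\mc V:H^k\to H^{k-1}$ is bounded, $\mb L$ is a generator as well. The semigroups for different $k$ agree.

Let $|\mb u|_k^2=\sum_{|\alpha|=k-1}\big(\|\nabla\partial^\alpha u_1\|_{L^2}^2+\|\partial^\alpha u_2\|_{L^2}^2\big)$. We commute the linear equation with $\partial^\alpha$ and integrate by parts. The boundary terms are nonpositive because $r>1$, and so
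\[
\tfrac12\partial_\tau|\mb u|_k^2\leq\big(\tfrac32-k+C_0\big)|\mb u|_k^2+C_k|\mb u|_k\|\mb u\|_{k-1}.
\]
Here $C_0$ depends only on the supremum of the first order coefficients of $\mc V$, and is universal. For large $k$ we conclude that
\[
\|\mb S(\tau)\mb u\|_k\leq Ce^{-\tau}\|\mb u\|_k+C(\tau)\|\mb u\|_{k-1}.
\]
By Hennion's theorem \cite{Hen}, such an inequality for all $\tau\in\mathbb N$, together with compactness of $\mc H_k\hookrightarrow\mc H_{k-1}$, bounds the essential spectral radius by $e^{-1}$. The statement about the spectrum follows; see \cite[Corollary IV.2.11]{EN}. Finally, the Riesz projections for different $k\geq k_0$ agree on a dense subspace and have finite rank. Their ranges thus coincide and consist of smooth functions.
\end{proof}

\section{Spectral analysis of $\mb L$}\label{Sec:Spec}

\begin{proposition}\label{Prop:Spec}
Let $k\geq k_0$. The spectrum of $\mb L$ in $\Re\la\geq0$ is $\{0,1\}$. Let $\mb P_0,\mb P_1$ be the Riesz projections, and put $\mb Q=\mb I-\mb P_0-\mb P_1$.
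\begin{enumerate}
\item[(i)] The space $\rg\mb P_1$ has dimension four and is generated by the spacetime translations of $\Phi$. On it $\mb L=\mb I$.
\item[(ii)] The space $\rg\mb P_0$ is the direct sum of three spaces of Cauchy data. The first belongs to the solutions $\Ad g^{-1}\zeta_L+\Ad g\,\zeta_R$, with $\zeta_L,\zeta_R\in\mf g$, which come from the action of $G\times G$. The second is generated by the three boosts. The third belongs to the solutions in \eqref{Eq:Jordan}.
\item[(iii)] There is $\gamma\in(0,\frac12)$ such that $\|\mb S(\tau)\mb Q\|\lesssim e^{-2\gamma\tau}$.
\end{enumerate}
\end{proposition}

The operator \eqref{Eq:J} preserves the spin $s$, the orbital angular momentum $\ell$ and the total angular momentum $j$, where $|\ell-s|\leq j\leq\ell+s$. In the sector $(s,\ell,j)$,
\[
\mc S\cdot\mc S=-s(s+1),\qquad \mc S\cdot\Omega=\nu:=\tfrac12\big(j(j+1)-\ell(\ell+1)-s(s+1)\big).
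\]
The eigenvalue equation for the radial coefficient is therefore
\begin{multline}\label{Eq:ODE}
(1-\rho^2)\psi''+\Big(\frac2\rho-2(\la+1)\rho\Big)\psi'-\la(\la+1)\psi\\
=\Big(\frac{\ell(\ell+1)}{\rho^2}+4\nu w-4s(s+1)(1-\rho^2)w^2\Big)\psi.
\end{multline}
Let $\psi_\la=\rho^\ell(1+O(\rho^2))$ be the solution that is regular at the origin. It is entire in $\la$. Let $n(\la)$ be the largest $n\geq0$ such that $\psi_\la,\partial_\la\psi_\la,\dots,\partial_\la^{n-1}\psi_\la$ are smooth on $[0,1]$.

The point $\rho=1$ is a regular singular point, so a solution that is smooth there is analytic there. A generalized eigenfunction is thus determined by its restriction to $\rho<1$, where its radial coefficients are combinations of the functions $\partial_\la^i\psi_\la$. It follows that the algebraic multiplicity of $\la$ in a sector is at most $n(\la)$ times the dimension of its space of angular functions.

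\begin{lemma}\label{Lem:l0}
Let $\ell=0$ and $\Re\la\geq0$. Then $n(0)=1$ for $s\in\{0,1\}$, $n(0)=2$ for $s=\frac12$, and $n(1)=1$ for $s=1$. In all other cases $n(\la)=0$.
\end{lemma}

\begin{proof}
With $\rho=\tanh y$, the function $Y=\rho(1-\rho^2)^{(\la-1)/2}\psi$ solves the P\"oschl--Teller equation
\[
Y''=\big((\la-1)^2-4s(s+1)\cosh^{-2}2y\big)Y.
\]
Hence for $\rho<1$
\begin{equation}\label{Eq:Hyp}
\psi_\la=w^{\frac{\la+1}2}\,{}_2F_1\big(A,B;\tfrac32;\sin^2f\big),\qquad A=\frac{\la+1-2s}4,\quad B=\frac{\la+3+2s}4.
\end{equation}
Here $\Re A\geq-\frac14$ and $\Re B>0$, and $\cos f$ has a simple zero at $\rho=1$. If $\la$ is not an odd integer, Gauss' connection formula writes the hypergeometric factor as
\[
E_\la+\frac{\Gamma(\frac32)\Gamma(\frac{\la-1}2)}{\Gamma(A)\Gamma(B)}(\cos f)^{1-\la}H_\la,
\]
where $E_\la$ and $H_\la$ are analytic in $\la$ and $\cos^2f$, and $H_\la=1$ at $\rho=1$. If $\la$ is an odd integer, the factor is unbounded unless $A=0$. So $\psi_\la$ is smooth precisely when $\la=0$ or $A=0$.

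At $\la=0$, each $\la$-derivative of $(\cos f)^{1-\la}$ produces a logarithm. Thus $n(0)$ is one more than the order of vanishing of $1/\Gamma(A)$. This order is $1$ for $s=\frac12$ and $0$ otherwise. For $s=\la=1$, the $\la$-derivative of the hypergeometric factor is $-\frac14\log\cos^2f$, which is unbounded.
\end{proof}

\begin{lemma}\label{Lem:l1}
Let $\ell\geq1$ and $\Re\la\geq0$. Then $n(\la)=1$ if $(s,\ell,j,\la)$ is one of
\[
(1,1,0,1),\qquad(1,1,1,0),\qquad(1,2,1,0),\qquad(\tfrac12,1,\tfrac12,0),
\]
and $n(\la)=0$ otherwise.
\end{lemma}

\begin{proof}
Put $y=1/\rho$ and $z=1/(1+y^2)$. The function $F=\rho^\la\psi$ solves
\[
F_{yy}-(\la+y\partial_y)(\la-1+y\partial_y)F+\big[\ell(\ell+1)+4(\nu-s(s+1))z+8s(s+1)z^2\big]F=0.
\]
Let $\sigma=0$ if $j=\ell-s$, and $\sigma=1$ otherwise. We expand
\[
\rho^\la\psi_\la=y^\sigma\sum_{n\geq0}c_nz^{P_n/2},\qquad c_0=1,\qquad M_n=\ell+2n,\qquad P_n=\la+\sigma+M_n.
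\]
In the variable $z$ the singular points are $0,\frac12,1,\infty$, and $z=\frac12$ corresponds to $\rho=1$. So if $\psi_\la$ is smooth, then $\sum c_nz^n$ has radius of convergence at least $1$. If $\partial_\la\psi_\la$ is smooth too, the same holds for $\sum\partial_\la c_nz^n$.

With $\pi_n=P_n-2s$ and $Q_n=2n(2n+2\ell+1)$, the equation becomes
\begin{equation}\label{Eq:Rec}
Q_{n+1}c_{n+1}=B_nc_n-2(\pi_n+4s)\pi_{n-1}c_{n-1},\qquad c_{-1}=0,
\end{equation}
where
\begin{align*}
B_n&=P_n^2+2P_n(M_n+2-\sigma)+4(\nu-s(s+1))\\
&=\pi_n(P_n+2s+2M_n+4-2\sigma)+d_n,\qquad d_n=4s(M_n+1-\sigma)+4\nu.
\end{align*}
If $\sigma=0$, then $\nu=-s(\ell+1)$ and $d_n=8sn$. If $\sigma=1$, then $d_n=8sn+4(s\ell+\nu)\geq8sn$. Thus $d_0\geq0$, with equality exactly when $j=\ell-s$ or $(s,\ell,j)=(1,1,1)$. Also $\Re\pi_n\geq p_n:=M_n+\sigma-2s$, which is positive for $n\geq1$, and $p_0\geq0$ if $d_0>0$.

Writing $Q_{n+1}c_{n+1}/c_n=\pi_ny_n$, we turn \eqref{Eq:Rec} into
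\[
y_n=P_n+2s+2M_n+4-2\sigma-x_n+\frac{d_n-4sx_n}{\pi_n},\qquad x_{n+1}=\frac{2Q_{n+1}}{y_n},\qquad x_0=0.
\]
If $d_0=0$, the fraction is omitted for $n=0$. If $d_0>0=\pi_0$, we set $y_0=\infty$ and $x_1=0$. We have $\Re y_0\geq3\ell+4+2s-\sigma$. For $n\geq1$ we use $\Re(1/\pi_n)\geq p_n|\pi_n|^{-2}$ and complete the square in $|\pi_n|^{-1}$, which gives
\begin{equation}\label{Eq:Lower}
\Re y_n\geq3M_n+4+2s-\sigma-|x_n|-\frac{4s^2|x_n|^2}{d_np_n}.
\end{equation}
The last term is absent for $s=0$.

We claim that $|x_n|\leq3n$ for all $n$. The bound for $x_{n+1}$ follows from $\Re y_n\geq\frac43(2n+2\ell+3)$, and this holds for $n=0$. By \eqref{Eq:Lower}, the step from $n\geq1$ to $n+1$ works whenever
\begin{equation}\label{Eq:Step}
\frac{n+\ell}3+2s-\sigma\geq\frac{36s^2n^2}{d_np_n}.
\end{equation}
This is trivial for $s=0$. The remaining cases are as follows.
\[
\begin{array}{l|c|c|c}
\text{case}&\text{left side at least}&\text{right side at most}&\eqref{Eq:Step}\text{ holds for}\\ \hline
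s=\frac12,\ \sigma=0&5/3&9/8&n\geq1\\
s=\frac12,\ \sigma=1&(n+1)/3&9n/(8n+8)&n\geq1\\
s=1,\ \ell\geq2,\ \sigma=0&3&9/4&n\geq1\\
s=1,\ \ell\geq2,\ \sigma=1&(n+5)/3&9n/(4n+2)&n\geq1\\
s=1,\ \ell=1,\ \sigma=0&(n+7)/3&9n/(4n-2)&n\geq2\\
s=1,\ \ell=1,\ \sigma=1&(n+4)/3&9/4&n\geq3
\end{array}
\]
For the last two rows we take the first steps directly from \eqref{Eq:Lower}, using $Q_1=10$, $Q_2=28$ and $Q_3=54$. If $\sigma=0$, we find in turn
\[
\Re y_0\geq9,\qquad|x_1|\leq\tfrac{20}9,\qquad\Re y_1>10,\qquad|x_2|<6.
\]
If $\sigma=1$, we find
\[
\Re y_0\geq8,\quad|x_1|\leq\tfrac52,\quad\Re y_1>9.9,\quad|x_2|<5.7,\quad\Re y_2>12,\quad|x_3|<9.
\]
This proves the claim.

Consequently $c_n=B_0\tilde c_n$ for $n\geq1$, where the $\tilde c_n$ are nonzero and continuous on $\Re\la\geq0$, and
\[
\Big|\frac{\tilde c_{n+1}}{\tilde c_n}\Big|=\frac{2|\pi_n|}{|x_{n+1}|}\geq\frac{2p_n}{3n+3}\longrightarrow\frac43.
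\]
The series $\sum\tilde c_nz^n$ thus has radius of convergence at most $\frac34$, and $\psi_\la$ is smooth exactly when $B_0=0$. Since $\Re y_0>0$, this happens only for $d_0=\pi_0=0$, which gives the four listed cases. These zeros of $B_0$ are simple. At them $\partial_\la c_n=(\partial_\la B_0)\tilde c_n$, so $\partial_\la\psi_\la$ is not smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Spec}]
By the two lemmas, only $0$ and $1$ can be eigenvalues in $\Re\la\geq0$, and
\[
\dim\rg\mb P_1\leq4,\qquad\dim\rg\mb P_0\leq9+\dim\mf c+3\dim\mf m.
\]
We check that the listed solutions attain these bounds. The $\mf s$-valued ones can be written as vector fields in $\xi$, acting on $\Phi$. Translations give $\xi$ and the constant fields. The action of $\mf s\times\mf s$ gives $c\times\xi$ and $(1-\rho^2)c+2(c\cdot\xi)\xi$, and boosts give $c-(c\cdot\xi)\xi$, for $c\in\R^3$. These are independent. The $\mf c$-valued solutions are the constants. The $\mf m$-valued solutions are
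\begin{equation}\label{Eq:mModes}
2\cos\tfrac f2\,\big((\tau+\chi)a+a_1\big)+\sin\tfrac f2\,Ja_2,\qquad a,a_1,a_2\in\mf m.
\end{equation}
This proves (i) and (ii). Part (iii) follows from Proposition \ref{Prop:Semi} and the spectral decomposition of semigroups with negative essential growth bound \cite[Theorem V.3.1]{EN}.
\end{proof}

In particular, $\mb L$ is invertible on $\ker\mb P_0$ for every $k\geq k_0$. Its inverse preserves smoothness and each sector.

\section{Construction of approximate solutions}\label{Sec:Approx}

\noindent In this section $r=4$, and error terms are understood to hold with all derivatives on $\overline{\B_4}$.

\subsection{The second order correction}
For $\theta$ from \eqref{Def:chi}, put
\[
\Sigma=-2\partial^\mu\theta\,\partial_\mu\theta=2\big(1+2\rho h-(1-\rho^2)h^2\big).
\]
Since $1+2\rho h=f/\sin f$, we have
\begin{equation}\label{Eq:Sigma}
\Sigma\leq\pi\ \text{ on }[0,1],\qquad\Sigma(1)=\pi,\qquad1+2h(1)=\tfrac\pi2.
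\end{equation}
By Lemma \ref{Lem:Alg}, the term in \eqref{Eq:Twist} that is quadratic in $a$ equals $-\frac12\Sigma\sin f\,(|a|^2\omega+\mu_\omega)$ when $V=\Phi$. We cancel it by taking $V=ge^{\psi_2}g$, with
\[
\psi_2=\tfrac12\big(\alpha(\rho)|a|^2\omega-\beta(\rho)\mu_\omega\big).
\]
By \eqref{Eq:ODE}, this requires
\begin{equation}\label{Eq:ab}
(\mc A+16w^2)\alpha=\Sigma\sin f=-\mc A\beta,\qquad\mc A=(1-\rho^2)\Big(\partial_\rho^2+\frac2\rho\partial_\rho\Big)-\frac2{\rho^2}.
\end{equation}
These are the static equations in the sectors $(1,1,0)$ and $(0,1,1)$, where $0$ is not an eigenvalue. They therefore have unique smooth odd solutions, which do not depend on $G$.

\begin{lemma}\label{Lem:Sign}
We have $\alpha(1)=\beta(1)=\frac\pi2$ and $D:=\beta'(1)-\alpha'(1)>0$.
\end{lemma}

\begin{proof}
Evaluating \eqref{Eq:ab} at $\rho=1$ gives the first claim. At a positive interior maximum of $\beta$ on $[0,1]$ we have $2\beta\leq2\beta/\rho^2\leq\Sigma\sin f\leq\pi$. Hence $\beta\leq\beta(1)$ on $[0,1]$, and $\beta'(1)\geq0$.

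Next, write $\alpha=\big(\frac\pi2+(1-\rho^2)y\big)\sin f$. Then $y$ is smooth and even. A computation and \eqref{Eq:Sigma} give
\[
-(1-\rho^2)\Big(y''+\frac{4w}\rho y'\Big)+4\rho y'+(2+4w)y=\frac{2\pi w-\Sigma}{1-\rho^2}\geq\pi w
\]
on $[0,1]$. At a minimum point of $y$, including either endpoint, the derivative terms on the left are nonpositive. So $y>0$, and $\alpha'(1)=-2y(1)<0$.
\end{proof}

\subsection{The law for the velocity}
Put $c_*=D/\pi$.

\begin{proposition}\label{Prop:Approx}
There are homogeneous cubic maps $a\mapsto\psi_3\in C^\infty(\overline{\B_4};\mf m)$ and $a\mapsto z_3\in\mf m$ with the following property. Let $z(a)=a+z_3(a)$, and let $a,L,R$ solve
\begin{equation}\label{Eq:Law}
a'=-c_*|a|^2a,\qquad L'=Lz(a),\qquad R'=z(a)R,
\end{equation}
with $a$ small. Then
\begin{equation}\label{Def:Uapp}
U^{\rm app}=L\,e^{\chi a}\,g\,e^{\psi_2+\psi_3}g\,e^{\chi a}R
\end{equation}
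satisfies $\mc E(U^{\rm app})=O(|a|^4)$.
\end{proposition}

\begin{proof}
We first allow $a'=\mf q(a)$ with an unknown cubic map $\mf q$. It suffices to compute $\mc E$ at $\tau=0$ with $L=R=1$.

\emph{Step 1: Solvability.} For $\psi_3=z_3=\mf q=0$, the map \eqref{Def:Uapp} is $e^{\theta a}Ve^{\theta a}$. By construction, its error is $\Ad g^{-1}E_3+O(|a|^4)$, with $E_3$ cubic in $a$. Conjugation by $\iota$ replaces $a$ by $-a$, so $E_3$ takes values in $\mf m$. The map is also fixed by the symmetry $U(\xi)\mapsto\iota U(-\xi)^{-1}\iota$. Since $\mc E(U^{-1})=-\Ad U\,\mc E(U)$, it follows that $E_3$ is even in $\xi$.

Restoring $\psi_3,z_3,\mf q$ adds to $E_3$ the term
\[
\mc J\Big(\psi_3+2\cos\tfrac f2\,\big[\tau z_3+(\tfrac12\tau^2+\tau\chi)\mf q\big]\Big).
\]
Let $\mb F=(0,E_3)$. The equation $\partial_\tau\mb u=\mb L\mb u+\mb F$ has the smooth solution
\[
\mb u=-\mb L^{-1}(\mb I-\mb P_0)\mb F+\int_0^\tau\mb S(\tau')\mb P_0\mb F\,d\tau',
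\]
and its first component satisfies $\mc Ju_1=-E_3$. As $\mb F$ is even and $\mf m$-valued, the first component of $\mb S(\tau)\mb P_0\mb F$ has the form \eqref{Eq:mModes} with $a_2=0$. So $u_1$ has the required form. This defines $\psi_3,z_3,\mf q$, and gives $\mc E(U^{\rm app})=O(|a|^4)$.

\emph{Step 2: An identity on the lightcone.} For any smooth $U$, let $A_\pm=U^{-1}(\partial_t\pm\partial_r)U$, where $r=|x-X|$. The Maurer--Cartan equation gives
\[
\partial^\mu(U^{-1}\partial_\mu U)=-(\partial_t-\partial_r)A_++\tfrac12[A_+,A_-]+\frac{A_+-A_-}r+\frac1{r^2}\operatorname{div}_{\mathbb S^2}(U^{-1}\nabla_{\mathbb S^2}U).
\]
At $\rho=1$ we have $r(\partial_t-\partial_r)=\partial_\tau$. With $q=U^{-1}\partial_\tau U$ and $p=U^{-1}\partial_\rho U$, we also have $rA_-=q$ and $rA_+=q+2p$ there. Averaging over the sphere, we obtain
\begin{equation}\label{Eq:Cone}
\partial_\tau\mean{q+2p}+\mean{q-[p,q]}=-\mean{\mc E(U)}\qquad\text{at }\rho=1.
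\end{equation}

\emph{Step 3: Computation of $\mf q$.} At $\rho=1$ we have $\chi=0$, $f'=1$ and $e^{-fJ}=-J$. Moreover, $\ad\psi_2$ commutes with $J$. For $U^{\rm app}$ it follows that
\begin{align*}
\Ad R\,q&=(1-J)z(a)+J[\psi_2,a]+O(|a|^4),\\
\Ad R\,p&=\omega+h(1)(1-J)a+\partial_\rho\psi_2+O(|a|^3).
\end{align*}
Both $J$ and $\psi_2$ are odd in $\omega$. Hence $\Ad R\mean{q+2p}=\frac\pi2a+O(|a|^3)$, by \eqref{Eq:Sigma}. Since $[z(a),a]=O(|a|^4)$, the first term in \eqref{Eq:Cone} is $\frac\pi2\mf q+O(|a|^4)$ at $R=1$. The second is
\[
\big\langle(1-J)q-[\partial_\rho\psi_2,(1-J)a]\big\rangle+O(|a|^4)=\big\langle J[\psi_2+\partial_\rho\psi_2,a]\big\rangle+O(|a|^4),
\]
where we used $(1-J)^2=-2J$. Now $J[\omega,a]=-a$, so Lemmas \ref{Lem:Alg} and \ref{Lem:Sign} yield
\[
\tfrac\pi2\,\mf q=\tfrac12\big(\alpha+\alpha'-\beta-\beta'\big)(1)\,|a|^2a=-\tfrac D2|a|^2a.\qedhere
\]
\end{proof}

\subsection{Boosts}
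From now on $r=3$. We fix $k\geq\max(k_0,3)$ and drop it from the notation.

The group $G\times G$ acts on Cauchy data by left and right multiplication. In the chart, this action is pointwise in $(\xi,u_1,u_2)$, so it is smooth near the origin of $\mc H$. We denote its generator by $\mb Z(\mb u)\zeta$, where $\zeta=(\zeta_L,\zeta_R)\in\mf g\times\mf g$.

A boost with small velocity $v$ acts by $(\tau,\xi)\mapsto(\tau+\sigma_v(\xi),m_v(\xi))$, where $\sigma_v,m_v$ are smooth and $m_v(\overline{\B_3})\subseteq\B_4$. Let $\mb W(v,a)$ be the Cauchy data at $\tau=0$ of the boosted map \eqref{Def:Uapp}, for the solution of \eqref{Eq:Law} that starts at $(a,1,1)$. Then $\mb W$ is smooth, and $\mb W(v,0)$ is the data of $\Phi_v$.

The system \eqref{Eq:Law} is autonomous and invariant under left translation of $L$ and right translation of $R$. So the data of the boosted map at time $\tau$ are $\mb W(v,a(\tau))$, multiplied by $L(\tau)$ and $R(\tau)$. Lorentz invariance and Proposition \ref{Prop:Approx} now give
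\begin{equation}\label{Eq:W}
\partial_a\mb W\,(-c_*|a|^2a)+\mb Z(\mb W)\big(z(a),z(a)\big)=\mb L\mb W+\mb N(\mb W)+O(|a|^4).
\end{equation}
Let $\mf z\subseteq\mf g\times\mf g$ consist of the pairs whose $\mf c$-components agree. By Proposition \ref{Prop:Spec},
\begin{equation}\label{Eq:Iso}
(\zeta,v,a)\mapsto\mb Z(0)\zeta+D\mb W(0)(v,a)\quad\text{is an isomorphism }\mf z\times\R^3\times\mf m\to\rg\mb P_0.
\end{equation}

\section{Construction of solutions near the singularity}\label{Sec:Strong}

\subsection{Modulation equations}
We look for a solution whose Cauchy data at time $\tau$ are
\[
\mb u=\mb W(v,a)+\mb e,\qquad\mb P_0\mb e=0,
\]
multiplied by $L(\tau)$ and $R(\tau)$, where $\zeta=(L^{-1}L',R'R^{-1})\in\mf z$. Then \eqref{Eq:WM} is equivalent to
\[
\partial_\tau\mb u=\mb L\mb u+\mb N(\mb u)-\mb Z(\mb u)\zeta.
\]
Put $\tilde\zeta=\zeta-(z(a),z(a))$ and $\tilde a=a'+c_*|a|^2a$. Subtracting \eqref{Eq:W}, we get
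\begin{multline*}
\partial_\tau\mb e-\mb L\mb e=\mb N(\mb W+\mb e)-\mb N(\mb W)-\big(\mb Z(\mb W+\mb e)-\mb Z(\mb W)\big)\big(z(a),z(a)\big)+O(|a|^4)\\
-\mb Z(\mb W+\mb e)\tilde\zeta-\partial_v\mb W\,v'-\partial_a\mb W\,\tilde a.
\end{multline*}
By \eqref{Eq:Iso}, for small $(v,a,\mb e)$ there is a unique choice of $(\tilde\zeta,v',\tilde a)$ for which $\mb P_0$ annihilates the right side. We arrive at a semilinear system
\begin{equation}\label{Eq:Mod}
\big(\tilde\zeta,\ v',\ \tilde a,\ \partial_\tau\mb e-\mb L\mb e\big)=F(v,a,\mb e),
\end{equation}
where $F$ is smooth and
\begin{equation}\label{Eq:F}
|F|\lesssim|a|^4+(|v|+|a|+\|\mb e\|)\|\mb e\|.
\end{equation}
This system is locally well posed, and solutions continue as long as they stay small. For smooth data they are smooth, by persistence of regularity, and they give wave maps in the cone $|x-X|\leq3(T-t)$.

The whole construction commutes with $\Ad\iota$. Write $\mb e=\mb e_++\mb e_-$, where $\mb e_-$ is the $\mf m$-valued part, and let $F_-$ collect the $\mf m$-valued components of $F$. Then $F_-$ is odd in $(a,\mb e_-)$. In particular, $F_-(v,a,0)=O(|a|^5)$, and $F_-(v,0,\mb e_+)=0$. Therefore
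\begin{equation}\label{Eq:Fodd}
|F_-|\lesssim|a|^5+|a|\,\|\mb e\|+(|v|+\|\mb e\|)\|\mb e_-\|.
\end{equation}

\subsection{Choice of the singular point}
Let $\delta>0$ be small, and put $\varepsilon=\delta^2$. For $(T,X)$ near $(1,0)$, the data in similarity variables are $(U_0,TU_1)(X+T\xi)$. For the unperturbed solution they depend smoothly on $(T,X)$. Their derivative at $(1,0)$ is an isomorphism $\mb M:\R^4\to\rg\mb P_1$, by Proposition \ref{Prop:Spec}. The perturbation contributes $O(\varepsilon)$ in $\mc H$. So does its derivative in $(T,X)$, because $\mc U$ is defined with one extra derivative.

By \eqref{Eq:Iso} and the inverse function theorem, small data can be written in the modulated form, with $(L,R)(0)\in\exp\mf z$ near the identity and with smooth dependence on the data. For $\|\mb M(T-1,X)\|\leq2\delta$ we thus have
\begin{equation}\label{Eq:Init}
\|\mb P_1\mb e(0)-\mb M(T-1,X)\|+\|\mb Q\mb e(0)\|+|v(0)|+|a(0)|\lesssim\delta^2.
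\end{equation}
We will use $\|\mb e\|_*=\sup_{\tau\geq0}e^{2\gamma\tau}\|\mb S(\tau)\mb Q\mb e\|$, which is equivalent to $\|\mb Q\mb e\|$.

\begin{proposition}\label{Prop:Trap}
For large $K$ and sufficiently small $\delta$, every datum in $\mc U$ admits $(T,X)$ with $\|\mb M(T-1,X)\|\leq2\delta$ such that the solution of \eqref{Eq:Mod} is global and satisfies
\begin{equation}\label{Eq:Trap}
|v|+|a|\leq\delta,\qquad\max\big(\|\mb P_1\mb e\|,\|\mb e\|_*\big)\leq m:=\delta e^{-\gamma\tau}+K|a|^4.
\end{equation}
\end{proposition}

\begin{proof}
We take $K\delta\leq1$, so that the constants below do not depend on $K$. As long as \eqref{Eq:Trap} holds, \eqref{Eq:F} gives $|F|\lesssim\delta^2e^{-\gamma\tau}+|a|^4\lesssim(\delta+K^{-1})m$. In particular,
\begin{equation}\label{Eq:r}
\big|a'+c_*|a|^2a\big|+|v'|\lesssim\delta^2e^{-\gamma\tau}+|a|^4.
\end{equation}
Since $c_*>0$, integration yields
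\begin{equation}\label{Eq:Int}
|v|+|a|+\int_0^\tau|a|^3\lesssim\delta^2,
\end{equation}
so the first bound in \eqref{Eq:Trap} is never attained. From \eqref{Eq:r} we also get $-(\gamma+C\delta)m\leq m'\leq C\delta m$.

The upper right derivative of $\|\mb e\|_*$ is at most $-2\gamma\|\mb e\|_*+C|F|$. For large $K$ and small $\delta$, this is less than $m'$ whenever $\|\mb e\|_*=m$. So the bound on $\|\mb e\|_*$ persists. On the other hand, if $\|\mb P_1\mb e\|=m$, then $\partial_\tau\|\mb P_1\mb e\|\geq m-C|F|>m'$. Thus a solution can leave \eqref{Eq:Trap} only through $\|\mb P_1\mb e\|=m$, and it does so transversally.

Suppose that the solution leaves for every admissible $(T,X)$. Let $\tau_*$ be the first time at which $\|\mb P_1\mb e\|\geq m$. By transversality, $\tau_*$ is continuous in $(T,X)$. Hence $\mb P_1\mb e(\tau_*)$ defines a continuous nonvanishing map on a closed four-dimensional ball. By \eqref{Eq:Init}, on the boundary we have $\tau_*=0$, and the map is homotopic to $\mb M$ through nonvanishing maps. This contradicts Brouwer's theorem.
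\end{proof}

\subsection{Asymptotics of the parameters}

\begin{proposition}\label{Prop:Dich}
A global solution that satisfies \eqref{Eq:Init} and \eqref{Eq:Trap} obeys one of the following alternatives.
\begin{enumerate}
\item[(a)] $|a|\leq\delta e^{-\gamma\tau}$ for all $\tau\geq0$. Then $\|\mb e\|\lesssim\delta e^{-\gamma\tau}$, and $L,R,v$ converge exponentially.
\item[(b)] There is $b\in\mf m$ with $|b|=\sqrt{2/c_*}$ such that
\[
a=\frac b{2\sqrt\tau}+O(\tau^{-3/2}\log\tau),\qquad\|\mb e\|=O(\tau^{-2}).
\]
Moreover, $Le^{-\sqrt\tau b}$, $e^{-\sqrt\tau b}R$ and $v$ converge at the rate $\tau^{-1/2}\log\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conclusions in (a) follow from \eqref{Eq:F} and \eqref{Eq:Trap}. So suppose that $|a|>\delta e^{-\gamma\tau}$ at some time. While this holds, \eqref{Eq:r} gives $|a|'\geq-C\delta|a|$. The inequality therefore persists, and $|a|\geq ce^{-\gamma\tau/2}$ from then on, for some $c>0$.

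By \eqref{Eq:Int} and the boundedness of $a'$, we have $a\to0$. Then \eqref{Eq:r} shows that $(\log|a|)'\to0$, so $e^{-\gamma\tau}=o(|a|^4)$. Consequently $(|a|^{-2})'=2c_*+O(|a|)$, which gives $|a|\simeq\tau^{-1/2}$ and $\|\mb e\|=O(\tau^{-2})$.

Since $\rg\mb P_1$ is $\mf s$-valued, $\mb e_-=\mb Q\mb e_-$. By \eqref{Eq:Fodd}, the upper right derivative of $\|\mb e_-\|_*$ is at most $-\gamma\|\mb e_-\|_*+O(\tau^{-5/2})$. Thus $\|\mb e_-\|=O(\tau^{-5/2})$, and \eqref{Eq:Fodd} improves the equation for $a$ to
\[
a'=-c_*|a|^2a+O(\tau^{-5/2}).
\]
Hence $|a|^{-2}=2c_*\tau+O(\log\tau)$ and $(a/|a|)'=O(\tau^{-2})$. This proves the expansion of $a$.

Finally, $v'=O(\tau^{-2})$, and both components of $\zeta$ equal $b/(2\sqrt\tau)+O(\tau^{-3/2}\log\tau)$. The derivative
\[
\big(Le^{-\sqrt\tau b}\big)'=L\Big(\zeta_L-\frac b{2\sqrt\tau}\Big)e^{-\sqrt\tau b}
\]
is therefore $O(\tau^{-3/2}\log\tau)$, because $G$ consists of unitary matrices. The same holds for $e^{-\sqrt\tau b}R$.
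\end{proof}

\section{Proof of the main result}\label{Sec:Proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Take $(T,X)$ from Proposition \ref{Prop:Trap}, and put $\kappa=\sqrt{2/c_*}=\sqrt{2\pi/D}$. We have $\mb W(v,a)=\mb W(v,0)+O(|a|)$. So Proposition \ref{Prop:Dich} gives \eqref{Eq:Asym} on $\B_3$ with the stated rates, where $b=0$ in case (a). It also gives the corresponding convergence of the time derivative. The gradient blowup follows by Sobolev embedding.

\emph{The exterior region.} In quaternionic notation, the unperturbed solution is
\[
\frac{(1-t+x)^2}{(1-t)^2+|x|^2},
\]
which is smooth on $\R^{1+3}\setminus\{(1,0)\}$. Its derivatives are bounded uniformly on the backward lightcones with vertices $(\frac54,x_0)$, $|x_0|\geq\frac12$, truncated at $t=0$. By Cauchy stability, data that are close to it in $H^k\times H^{k-1}$ on the base of such a cone give a smooth solution in the cone, and this solution stays close to it. In particular, $U$ is smooth on $[0,T]\times\{|x|\geq\frac12\}$.

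Now let $0<|x_0-X|=d\leq\frac34$. Up to the time $t_0=T-d$, the points $(t,x_0)$ lie in the cone treated in Section \ref{Sec:Strong}. We rescale the solution at $t_0$ by the factor $d$ and remove $L$ and $R$. By \eqref{Eq:Trap}, the resulting data are $O(\delta)$-close to $(\Phi,\Lambda\Phi)$ on $\B_3$. This ball contains the base of the cone with vertex $(\frac54,(x_0-X)/d)$. Hence $U$ is smooth near $(t,x_0)$ for $t_0\leq t\leq T$ as well. By finite speed of propagation, these local solutions agree on overlaps and are unique. This proves (i).

As $d\to0$, the rescaled data converge to those of $\Phi_v$. So the rescaled solution converges to the boosted self-similar solution, uniformly on these cones. For $x_0=X+(T-t)\xi$ with $|\xi|\geq3$ bounded, the similarity times of $t$ and $t_0$ differ by $\log|\xi|$, and the difference of their square roots tends to zero. This gives the locally uniform convergence in \eqref{Eq:Asym} and completes (ii).

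\emph{Openness.} By (i), the point $(T,X)$ is determined by the datum. Call a datum exceptional if alternative (a) holds, that is, if $b=0$. Let exceptional data converge to a datum in $\mc U$. Along a subsequence, their singular points converge. By continuous dependence on finite $\tau$-intervals, the limit datum and the limit point give a global solution that satisfies \eqref{Eq:Trap} and (a). So the exceptional set is closed in $\mc U$.

\emph{Density.} Fix a datum in $\mc U$. For small $c\in\mf m$, we modify it in the chart by adding the Cauchy data of $2\cos\frac f2\,(\tau+\chi)c$, cut off smoothly outside $\B_4$. We claim that at most one value of $c$ is exceptional.

Suppose that two values are, and denote by $[\,\cdot\,]$ the difference between the quantities of the two solutions. The initial data in $\mc H$ are a $C^1$ function of $(T,X,c)$, whose derivative is $O(\delta)$-close to $\mb M\oplus\partial_a\mb W(0)$. Therefore
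\begin{equation}\label{Eq:Transv}
|[v(0)]|+\|[\mb e(0)]\|\lesssim|[T]|+|[X]|+|[c]|\lesssim|[a(0)]|+\|[\mb P_1\mb e(0)]\|.
\end{equation}
By (a), the quantity
\[
N=\sup_{\tau\geq0}\Big(|[v]|+e^{\gamma\tau}\big(|[a]|+\|[\mb e]\|\big)\Big)
\]
is finite. The nonlinear terms in \eqref{Eq:Mod}, including $c_*|a|^2a$, vanish when $(a,\mb e)=0$, and their derivative vanishes at the origin. Their differences are thus bounded by $C\delta Ne^{-\gamma\tau}$. Integrating the equations for $a$ and $\mb P_1\mb e$ from $\tau=\infty$, we get
\[
|[a]|+\|[\mb P_1\mb e]\|\lesssim\delta Ne^{-\gamma\tau}.
\]
Integrating those for $v$ and $\mb Q\mb e$ from $\tau=0$, and using \eqref{Eq:Transv}, we get
\[
|[v]|+e^{\gamma\tau}\|[\mb Q\mb e]\|\lesssim|[v(0)]|+\|[\mb e(0)]\|+\delta N\lesssim\delta N.
\]
So $N\lesssim\delta N$, and $N=0$ for small $\delta$. By \eqref{Eq:Transv}, the two values of $c$ coincide. Since $\mf m\neq0$, every datum in $\mc U$ is a limit of data with $b\neq0$. This proves (iii).
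\end{proof}

\end{document}
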